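\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gK}{\mathfrak{K}}
\newcommand{\gX}{\mathfrak{X}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ue}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\dagger}
\newcommand{\pscal}[1]{\langle #1\rangle}
\newcommand{\dqed}{\hfill$\diamond$}

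\title{The dilute gas of bound fermion pairs\\ in the attractive Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fermions which attract each other strongly enough form bound pairs. At low
density these pairs are expected to behave like a Bose gas, whose scattering
length is given by a four-body problem. This is the Bose side of the BCS--BEC
crossover. Its mathematical study has so far relied on the BCS approximation
and its variants, which do not produce this scattering length.

We derive the expected behavior from the many-body Hamiltonian, for the
three-dimensional attractive Hubbard model and for every coupling at which two
particles bind. We determine the ground state energy to second order in the
density, and we show that the scattering length of two pairs is positive and
strictly smaller than its BCS value. We also prove that the pairs undergo
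complete Bose--Einstein condensation in the Gross--Pitaevskii regime.

The proof uses geometric localization in Fock space and a rescaled version of
Lewin's geometric convergence, which extracts a four-body scattering state from
the many-body ground state.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The simplest model for fermions with a short-range attraction is the attractive
Hubbard model. Its Hamiltonian for $n$ particles of spin up and $n$ particles
of spin down is
\begin{equation}\label{eq:intro_H}
-\sum_{j=1}^n\big(\Delta_{x_j}+\Delta_{y_j}\big)
-U\sum_{j,k=1}^n\delta_{x_j,y_k},\qquad U>0.
\end{equation}
The particles live on the discrete torus $(\Z/L\Z)^3$, and the wavefunction is
antisymmetric in the $x_j$ and in the $y_j$. When $U$ exceeds the critical
value $U_c\approx7.91$, two particles of opposite spin on $\Z^3$ have a bound
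state, called a \emph{dimer}. We denote its energy by $-\beta$ and its
effective mass by $m$.

The theory of the \emph{BCS--BEC crossover}, due to Leggett \cite{Leggett} and
to Nozi\`eres and Schmitt-Rink \cite{NSR}, predicts that a dilute system with
$U>U_c$ is a Bose gas of dimers. The same picture had been proposed for
excitons by Keldysh and Kozlov \cite{KK}. If $\rho=n/L^3$ is the density of
pairs, the ground state energy per site should therefore be
\begin{equation}\label{eq:intro_formula}
e(\rho)=-\beta\rho+\frac{2\pi\ga}{m}\,\rho^2+o(\rho^2),
\end{equation}
where $\ga$ is the scattering length of two dimers. The value of $\ga$ is a
delicate matter. For zero-range forces in the continuum, BCS theory gives twice
the scattering length of the fermions \cite{SRE}. Petrov, Salomon and
Shlyapnikov \cite{PSS} solved the four-body problem numerically and found the
factor $0.6$ instead. Their value is the one seen in Monte Carlo simulations
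\cite{ABCG}, in diagrammatic expansions \cite{LC} and in experiments with cold
atoms \cite{Navon}.

For \emph{elementary} bosons with repulsive interactions, the analogue of
\eqref{eq:intro_formula} is a theorem of Dyson \cite{Dyson} and of Lieb and
Yngvason \cite{LY}. The next order is also known \cite{YY,FS}. Condensation in
the Gross--Pitaevskii regime was proved by Lieb and Seiringer \cite{LS}, and a
recent preprint \cite{OA} treats hard spheres in the thermodynamic limit.
Dilute fermions with \emph{repulsive} interactions were studied in \cite{LSS}
and, for the Hubbard model, by Giuliani \cite{Giuliani} and by Seiringer and
Yin \cite{SY}. There are no bound states in any of these systems.

The closest results on bound pairs are those of Hainzl and Seiringer \cite{HS},
who derived Gross--Pitaevskii theory from the BCS functional. Their work was
extended to the dynamics \cite{HSch}, to Bogoliubov--Hartree--Fock theory
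\cite{BHS} and to domains with a boundary \cite{FLS}. In all these papers the
states are quasi-free from the outset, and the resulting coupling constant is a
Born approximation to the one in \eqref{eq:intro_formula}. As far as we know,
\eqref{eq:intro_formula} has not been derived from a many-body Hamiltonian in
three dimensions.

There are two obstacles. First, all the forces in \eqref{eq:intro_H} are
attractive. Only the Pauli principle can prevent the dimers from forming larger
molecules or a dense liquid, and \eqref{eq:intro_formula} would be false if
they did. Second, dimers exchange their constituents when they collide. The
Hamiltonian is not the sum of a kinetic energy of dimers and of a non-negative
potential, which is the structure used in \cite{Dyson,LY}.

\medskip

In this paper we prove \eqref{eq:intro_formula} for every $U>U_c$. More
precisely, Theorem~\ref{thm:energy} states that the lowest eigenvalue of
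\eqref{eq:intro_H} satisfies
\[
E_L(n)=-\beta n+\frac{2\pi\ga}{m}\,\frac{n(n-1)}{L^3}\,\big(1+o(1)\big)
\]
as $n/L^3\to0$, uniformly in $n\geq2$. The length $\ga$ is positive and
strictly smaller than its BCS value. Theorem~\ref{thm:BEC} states that the
dimers are completely condensed when $n/L$ stays bounded.

Our approach follows the geometric method of Lewin \cite{Lewin}, which was
designed for a fixed number of particles, some of which may escape to infinity.
In that method a state is localized in Fock space, as in \cite{DG}. One passes
to the limit in the density matrices, and one bounds the energy from below by
that of a limiting state with fewer particles. Here the number of particles is
not bounded, and the local limit of the ground state is the vacuum. The
information lies in the \emph{rate} of this convergence. A fixed region
contains one dimer with a probability of order $\rho$, and it should contain
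two with a probability of order $\rho^2$. We therefore take the four-particle
component of the localized state and divide it by $\rho^2$ before passing to
the limit. The limit is no longer normalizable: it is a scattering state of two
dimers. The energy is lower semi-continuous for this convergence, which is how
$\ga$ appears.

Two further ingredients make this possible. One is an exact representation of
the energy, measured from the dimer threshold, as a sum of non-negative and
almost local terms (Lemma~\ref{lem:squares}). The other is a bound of order
$\rho^2$ on the probability of finding three particles close to each other
(Proposition~\ref{prop:clusters}). It provides the compactness, and its proof
uses Lieb's spin reflection positivity \cite{Lieb}.

\medskip

Section~\ref{sec:notation} contains the notation and the representation of the
energy. In Section~\ref{sec:four} we define $\ga$ and prove the upper bound.
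Clusters are excluded in Section~\ref{sec:clusters}. In
Section~\ref{sec:geom} we construct the geometric limit and prove the two
theorems.

We work on the lattice with $U$ fixed. We do not treat the continuum model, and
our argument gives no rate for the error in \eqref{eq:intro_formula}.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{The Hamiltonian and its ground state}

Let $\T_L=(\Z/L\Z)^3$. On $\T_L$ and on $\Z^3$, we denote by $|x|$ the graph
distance to the origin and by $\ue$ any of the six unit vectors. The Laplacian
is $-\Delta f(x)=\sum_\ue(f(x)-f(x+\ue))$, with symbol
$p(k)=2\sum_{j=1}^3(1-\cos k_j)$. We identify a function $f$ with the operator
of convolution by $f$. Thus $fg$ is a convolution when no arguments are
written. We let $f_x=f(\cdot-x)$.

The annihilation operators for spin up and spin down are $a_x$ and $b_x$, the
vacuum is $\Omega$, and the total number operator is $\cN$. For real $f$ we let
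$a(f)=\sum_xf(x)a_x$, which has norm $\|f\|_2$, and similarly for $b$. The
operators
\[
B_x=b_xa_x
\]
commute with all annihilation operators and satisfy
\begin{equation}\label{eq:B}
a_xB_x=b_xB_x=0,\qquad B_x\,b^\dg(f)=b^\dg(f)B_x-f(x)a_x.
\end{equation}
The Hamiltonian on the Fock space over $\T_L$ is
\[
H_L=\sum_{x,y}(-\Delta)_{xy}\big(a_x^\dg a_y+b_x^\dg b_y\big)
-U\sum_xB_x^\dg B_x .
\]
The \emph{spin rotation} $a\mapsto b$, $b\mapsto-a$ leaves $B_x$ and $H_L$
invariant. We call $E_L(n)$ the lowest eigenvalue of $H_L$ with $n$ particles
of each spin. The following is contained in Theorem~1 of \cite{Lieb} and its
proof.

\begin{theorem}[Spin reflection positivity, Lieb]\label{thm:Lieb}
For $U>0$ the eigenvalue $E_L(n)$ is simple. Its normalized eigenvector can be
written $\Psi=\sum_{I,J}W_{IJ}\,a_I^\dg b_J^\dg\Omega$ with a positive definite
matrix $W$. Here $I,J$ are the subsets of $\T_L$ with $n$ elements, and
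$a_I^\dg$, $b_J^\dg$ are the products of the corresponding creation operators,
for a fixed ordering of the sites.
\end{theorem}

The letter $\Psi$ will always denote this ground state. By uniqueness, it is
invariant up to a phase under the symmetries of the lattice and under the spin
rotation. We use the positivity of $W$ only through the inequality
\begin{equation}\label{eq:RP}
\pscal{B_yB_0\Psi,B_zB_0\Psi}\geq0\qquad\text{for all }y,z.
\end{equation}
To see it, note that $B_yB_0=-(a_ya_0)(b_yb_0)$. The left side is then
${\rm Tr}(WTWT^*)$, where $T$ is the real matrix of $(a_ya_0)^\dg a_za_0$ in
the basis $a_I^\dg\Omega$.

A \emph{dilute sequence} is a sequence of pairs $(n,L)$ with $n\geq2$ and
$\rho=n/L^3\to0$. In particular $L\geq\rho^{-1/3}\to\infty$. Limits and the
symbols $o$, $O$ refer to such a sequence. Constants may depend on $U$.

\subsection{The dimer}

We fix $U>U_c$, where $U_c^{-1}=\int(2p(k))^{-1}dk$ and $dk$ is the normalized
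measure on $[-\pi,\pi]^3$. The binding energy $\beta>0$ is defined by
$U^{-1}=\int(2p(k)+\beta)^{-1}dk$. On $\Z^3$ we let
\[
t=-\Delta+\frac\beta2,\qquad \alpha=\frac U2\,t^{-1},\qquad
Z=\|\alpha\|_2^2,\qquad g^s=e^{-st}.
\]
Then $\alpha(0)=1$, and $\alpha(x-y)$ is the wavefunction of a dimer at rest.
Since $\alpha$ and its Fourier transform $\widehat\alpha$ are both positive,
\begin{equation}\label{eq:alpha}
0<\alpha(x)<1\qquad\text{for }x\neq0.
\end{equation}
A dimer of small momentum $P$ has the energy $-\beta+|P|^2/(2m)+O(|P|^4)$,
where
\[
\frac1m=\frac1Z\int\widehat\alpha(k)^2\cos k_1\,dk
=\frac1Z\sum_x\alpha(x)\alpha(x+\ue)>0.
\]

On $\T_L$ we make the same definitions, with $\beta$ replaced by the number
$\beta_L$ for which $\alpha(0)=1$. Green functions on the torus are the
periodizations of those on $\Z^3$, which are positive and decay exponentially.
Hence $0\leq\beta_L-\beta\leq Ce^{-cL}$. The functions defined on the torus
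converge pointwise to those on $\Z^3$, and we use the same letters for both.

Fix $\theta>0$ with $6(e^\theta-1)\leq\beta/4$. The norm
$\|f\|_*=\sum_xe^{\theta|x|}|f(x)|$ is submultiplicative for convolution.
Expanding $e^{-st}$ in powers of the hopping term gives
\begin{equation}\label{eq:decay}
\|g^s\|_*\leq e^{-\beta s/4},\qquad
\|(t+\lambda)^{-1}\|_*\leq\frac1{\lambda+\beta/4}\quad(\lambda\geq0),
\end{equation}
uniformly in $L$. These bounds justify the uses of dominated convergence below.

The operator $\cP^\dg=\sum_{x,y}\alpha(x-y)a_x^\dg b_y^\dg$ creates a dimer at
rest. It satisfies
\begin{equation}\label{eq:P}
[a(f),\cP^\dg]=b^\dg(\alpha f),\qquad
[b(f),\cP^\dg]=-a^\dg(\alpha f),\qquad B_x\cP^\dg\Omega=\Omega.
\end{equation}

\subsection{A local representation of the energy}

For each site $x$ and each $s>0$ we define
\begin{align*}
D^1_{x,s}&=a(tg^s_x)-\frac U2\,b^\dg(g^s_x)B_x,&
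D^3_{x,s}&=\frac U2\,b(g^s_x)B_x,\\
D^2_{x,s}&=b(tg^s_x)+\frac U2\,a^\dg(g^s_x)B_x,&
D^4_{x,s}&=\frac U2\,a(g^s_x)B_x.
\end{align*}
By \eqref{eq:P}, all these operators vanish on $\Omega$ and on $\cP^\dg\Omega$.
The first two test whether a particle near $x$ belongs to a dimer at rest. The
last two detect a third particle near a dimer.

\begin{lemma}[Sum of squares]\label{lem:squares}
On $\T_L$ we have
\begin{equation}\label{eq:squares}
\boxed{H_L+\frac{\beta_L}2\,\cN=\sum_xh_x,\qquad
h_x=2\sum_{j=1}^4\int_0^\infty(D^j_{x,s})^\dg D^j_{x,s}\,ds.}
\end{equation}
\end{lemma}

In particular, no cluster is more strongly bound per particle than a dimer. The
idea of completing a square with a cubic correction to the annihilation
operator was used for bosons by Brooks \cite{Brooks}. Integral representations
of exchange terms were used for fermions with point interactions by Moser and
Seiringer \cite{MS}.

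\begin{proof}
Write $g=g^s_x$. The anticommutation relations and $\partial_sg=-tg$ give
\begin{multline*}
\sum_{j=1}^4(D^j_{x,s})^\dg D^j_{x,s}
=a^\dg(tg)a(tg)+b^\dg(tg)b(tg)+\frac{U^2}2\|g\|_2^2\,B_x^\dg B_x\\
+\frac U2\Big(\partial_s\big(a^\dg(g)b^\dg(g)\big)B_x+{\rm h.c.}\Big).
\end{multline*}
We integrate over $s$. The last term gives $-UB_x^\dg B_x$. The third gives
$\frac U2B_x^\dg B_x$, since $\int_0^\infty\|g\|_2^2\,ds=(2t)^{-1}(0)=1/U$.
Finally
$\sum_x\int_0^\infty|tg^s_x\rangle\langle tg^s_x|\,ds
=\int_0^\infty t^2e^{-2st}ds=t/2$.
\end{proof}

The quantity to be computed is therefore
\begin{equation}\label{eq:eps}
\eps=\frac{E_L(n)+\beta_Ln}{L^3}=\pscal{\Psi,h_0\Psi}.
\end{equation}
The operators $D^1$ and $D^2$ allow us to express single particles in terms of
pairs. For $\lambda>0$, let
\[
\gamma=\lambda(t+\lambda)^{-1},\qquad
\eta=\alpha+\frac U{2\lambda}\delta_0,\qquad
R_z=\frac{2\lambda}U\int_0^\infty e^{-\lambda s}D^1_{z,s}\,ds,
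\]
and define $R'_z$ in the same way with $D^2_{z,s}$.

\begin{lemma}[Particles in terms of pairs]\label{lem:pairs}
We have $\eta\gamma=\alpha$ and
\begin{equation}\label{eq:pairs}
a_y=\sum_z\eta(y-z)\big(b^\dg(\gamma_z)B_z+R_z\big),\qquad
b_y=\sum_z\eta(y-z)\big(-a^\dg(\gamma_z)B_z+R'_z\big).
\end{equation}
Moreover $\|R_z\Psi\|+\|R'_z\Psi\|\leq C\sqrt{\lambda\eps}$.
\end{lemma}

\begin{proof}
Since $\eta=\frac U2(t^{-1}+\lambda^{-1})$, we have $\eta\gamma=\alpha$ and
$\frac2U\eta t\gamma=\delta_0$. The first formula follows because
$R_z=\frac2Ua(t\gamma_z)-b^\dg(\gamma_z)B_z$. The second is its image under the
spin rotation. The estimate follows from the Cauchy--Schwarz inequality in $s$.
\end{proof}

\section{The four-body problem}\label{sec:four}

\subsection{Definition and properties}

For $\bz=(x_1,x_2;y_1,y_2)$ we let $A(\bz)=b_{y_2}a_{x_2}b_{y_1}a_{x_1}$. A
\emph{four-body function} is a function $\psi$ on $(\Z^3)^4$ which is
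antisymmetric in $(x_1,x_2)$ and in $(y_1,y_2)$, and which satisfies
\begin{equation}\label{eq:growth}
|\psi(\bz)|\leq C\big(1+|x_1-x_2|\big).
\end{equation}
It represents the formal vector $\frac14\sum_\bz\psi(\bz)A(\bz)^\dg\Omega$. We
call it \emph{invariant} if it is unchanged when the four variables are
translated together. For invariant functions we use the scalar product per site
\[
\pscal{\psi,\psi'}_\gK=\frac14\sum_{x_2,y_1,y_2}
\overline{\psi(0,x_2;y_1,y_2)}\,\psi'(0,x_2;y_1,y_2),
\]
whenever the sum converges absolutely. The invariant functions of finite norm
form a Hilbert space $\gK$. Those supported on configurations of bounded
diameter form a dense subspace $\cD$.

The four-body Hamiltonian, measured from the energy of two dimers, is
\[
K=\sum_{j=1}^2(t_{x_j}+t_{y_j})-U\sum_{j,k=1}^2\delta_{x_j,y_k},
\]
where $t_{x_j}$ is $t$ acting on the variable $x_j$. It is bounded on $\gK$.
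Two independent dimers at rest are described by $\frac12(\cP^\dg)^2\Omega$,
that is, by
\[
\Phi(\bz)=\alpha_{11}\alpha_{22}-\alpha_{12}\alpha_{21},\qquad
\alpha_{jk}=\alpha(x_j-y_k).
\]
This function is not in $\gK$. However
\begin{equation}\label{eq:KPhi}
K\Phi=U(\delta_{x_1,y_1}+\delta_{x_2,y_2})\alpha_{12}\alpha_{21}
-U(\delta_{x_1,y_2}+\delta_{x_2,y_1})\alpha_{11}\alpha_{22}
\end{equation}
decays exponentially in the diameter of $\bz$.

\begin{definition}[Scattering length of two dimers]\label{def:a}
We define $\sigma$ and $\ga$ by
\begin{equation}\label{eq:def_a}
\boxed{\sigma=\inf_{\chi\in\cD}\pscal{\Phi+\chi,K(\Phi+\chi)}_\gK,\qquad
\frac{2\pi\ga}m=\frac\sigma{Z^2}.}
\end{equation}
\end{definition}

This is the usual variational definition of a scattering length
\cite[Appendix~C]{LSSY}, with the constant function replaced by the incoming
wave $\Phi/Z$.

\begin{example}[The BCS value]\label{ex:BCS}
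For $\chi=0$, formula \eqref{eq:KPhi} gives
\[
\sigma_{\rm BCS}=\pscal{\Phi,K\Phi}_\gK
=U\Big(\int\widehat\alpha(k)^3\,dk-Z^2\Big).
\]
This is the coefficient obtained from the BCS states $\exp(z\cP^\dg)\Omega$. We
call $\ga_{\rm BCS}$ the corresponding length. It is positive by the
Cauchy--Schwarz inequality, since $\int\widehat\alpha=1$ and $\widehat\alpha$
is not constant. In particular $K\Phi\neq0$, so there is a $\chi\in\cD$ with
$\pscal{\chi,K\Phi}_\gK<0$. Taking a small multiple of it shows that
$\ga<\ga_{\rm BCS}$.\dqed
\end{example}

We next write the four-body energy in the local form of
Lemma~\ref{lem:squares}. For a finite configuration $Y$ of particles with spin,
let $A_Y$ be the product of the corresponding annihilation operators, in a
fixed order. For a four-body function $\psi$ we set
\[
(D^j_{0,s}\psi)(Y)=\pscal{\Omega,A_YD^j_{0,s}\psi}.
\]
This is computed by moving the creation operator, if there is one, to the left.
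The result is a series in the values of $\psi$ with exponentially decaying
coefficients. It vanishes unless $Y$ has the appropriate spins and contains
$k_j$ particles, where
\[
k_1=k_2=3,\qquad k_3=k_4=1.
\]
We define
\[
\cE(\psi)=2\sum_{j=1}^4\int_0^\infty\sum_Y\big|(D^j_{0,s}\psi)(Y)\big|^2\,ds
\ \in[0,\infty].
\]
The same definitions apply when $\psi$ takes its values in a Hilbert space.
Note that $\sqrt\cE$ satisfies the triangle inequality. By Fatou's lemma, it is
lower semi-continuous for uniform convergence.

\begin{lemma}[Local form of the four-body energy]\label{lem:local}
The identity $\cE(\psi)=\pscal{\psi,K\psi}_\gK$ holds for $\psi\in\Phi+\cD$ and
for $\psi\in\gK$. Consequently $\cE\geq\sigma$ on $\Phi+\gK$, and
$\sigma\geq0$.
\end{lemma}

\begin{proof}
Let $\psi\in\cD$ or $\psi\in\Phi+\cD$. For large $L$, let $\psi_L$ be the
corresponding vector on $\T_L$, with $\Phi$ replaced by
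$\frac12(\cP^\dg)^2\Omega$. Lemma~\ref{lem:squares} and translation invariance
give
\begin{equation}\label{eq:torus_four}
\pscal{\psi_L,h_0\psi_L}=L^{-3}\pscal{\psi_L,(H_L+2\beta_L)\psi_L}.
\end{equation}
The right side tends to $\pscal{\psi,K\psi}_\gK$ by \eqref{eq:KPhi}. For the
left side, \eqref{eq:P} gives
$B_0\Phi=\cP^\dg\Omega-a^\dg(\alpha)b^\dg(\alpha)\Omega$, and hence
\[
D^1_{0,s}\Phi=\frac U2\,b^\dg(g^s)a^\dg(\alpha)b^\dg(\alpha)\Omega,\qquad
D^4_{0,s}\Phi=\frac U2\,b^\dg\big(\alpha g^s-\pscal{g^s,\alpha}\alpha\big)\Omega.
\]
The other two follow by spin rotation. Thus $(D^j_{0,s}\psi_L)(Y)$ decays
exponentially in $s$ and in the positions of the particles of $Y$, uniformly in
$L$. The left side of \eqref{eq:torus_four} therefore tends to $\cE(\psi)$.

Convergence in $\gK$ implies uniform convergence, so
$\cE(\psi)\leq\|K\|\,\|\psi\|_\gK^2$ on all of $\gK$. The remaining assertions
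follow by density.
\end{proof}

The functions which we obtain in Section~\ref{sec:geom} are only known through
their energy and through their behavior on two doubly occupied sites. The next
lemma says that this is enough.

\begin{lemma}[Relaxed variational principle]\label{lem:relaxed}
Let $\psi$ be an invariant, scalar four-body function, and let
$u(y)=\psi(y,0;y,0)$. If $\nabla u\in\ell^2(\Z^3)$ and $u(y)\to1$ at infinity,
then $\cE(\psi)\geq\sigma$.
\end{lemma}

\begin{proof}
We may assume that $\cE(\psi)<\infty$. Note that $u$ is even and bounded.

\medskip\noindent\textbf{Step 1: $\psi-u(x_1-x_2)\Phi$ belongs to $\gK$.}
We use \eqref{eq:pairs} on $\Z^3$ with $\lambda=1$. All the series converge
absolutely by \eqref{eq:growth}. The functions $R_z\psi$ are square-summable,
with a norm independent of $z$. Hence
\begin{equation}\label{eq:structure}
\psi(\bz)\simeq\sum_z\eta(x_1-z)\Big(\gamma(y_1-z)\psi(z,x_2;z,y_2)
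-\gamma(y_2-z)\psi(z,x_2;z,y_1)\Big),
\end{equation}
where $\simeq$ means that the difference is square-summable once one of the
four particles has been fixed at the origin. Let $w(x,y)=\psi(x,0;y,0)$. We
take $x_2=y_2=0$ in \eqref{eq:structure} and in its spin-rotated version. This
gives, modulo $\ell^2(\Z^3\times\Z^3)$,
\begin{align}
w(x,y)&\simeq\sum_z\eta(x-z)\big(\gamma(y-z)u(z)-\gamma(z)w(-z,y-z)\big),
\label{eq:w1}\\
w(x,y)&\simeq\sum_z\eta(y-z)\big(\gamma(x-z)u(z)-\gamma(z)w(x-z,-z)\big).
\label{eq:w2}
\end{align}
From \eqref{eq:w2} and \eqref{eq:growth} we get
$\|w(x,\cdot)\|_2\leq C(1+|x|)$. The last term of \eqref{eq:w1} is therefore
square-summable. In the first term we may replace $u(z)$ by $u(x)$, because
$\|u(\cdot-h)-u\|_2\leq|h|\,\|\nabla u\|_2$. Since $\eta\gamma=\alpha$, we
obtain $w(x,y)\simeq\alpha(x-y)u(x)$.

It follows that $\psi(z,x_2;z,y)=w(x_2-z,y-z)$ differs from
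$\alpha(x_2-y)u(x_2)$ by a function of $(x_2,y)$ whose $\ell^2$ norm is at most
$C(1+|z|)$. Inserting this in \eqref{eq:structure} with $x_1=0$ proves the
claim.

\medskip\noindent\textbf{Step 2: Approximation.}
Let $v$ be an even function of finite support, viewed as a function of
$x_1-x_2$. Then $v\Phi\in\gK$. Lemma~\ref{lem:local} and the discrete IMS
formula give
\[
\cE(v\Phi)=\pscal{|v|^2\Phi,K\Phi}_\gK
+\frac18\sum_{\bz:\,x_1=0}\ \sum_{\bz'\sim\bz}
|v(\bz)-v(\bz')|^2\,\Phi(\bz)\Phi(\bz'),
\]
where $\bz'\sim\bz$ means that one particle has moved by one step. Since
$\sum_{y_1,y_2}|\Phi(\bz)|^2\leq C$, we deduce that
\begin{equation}\label{eq:vPhi}
\cE(v\Phi)\leq C\big(\|v\|_\infty^2+\|\nabla v\|_2^2\big).
\end{equation}
Now take $v=u-1$ and $v_k=(|v|-1/k)_+\,v/|v|$. The functions $v_k$ are even and
finitely supported. They tend to $v$ uniformly, and $\nabla v_k\to\nabla v$ in
$\ell^2$ by dominated convergence. By lower semi-continuity \eqref{eq:vPhi}
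applies to $v-v_k$, so $\cE((v-v_k)\Phi)\to0$. By Step~1 the function
$\psi-(v-v_k)\Phi$ belongs to $\Phi+\gK$. Its energy is at least $\sigma$, and
the result follows.
\end{proof}

\subsection{Application: the upper bound}

\begin{proposition}[Upper bound]\label{prop:upper}
Along every dilute sequence,
\[
\eps\leq\frac{n(n-1)}{Z^2L^6}\big(\sigma+o(1)\big).
\]
In particular $\eps=O(\rho^2)$.
\end{proposition}

The trial state is a coupled-cluster state \cite{CK}, projected onto the sector
with $n$ pairs.

\begin{proof}
Fix $\chi\in\cD$; the constants in this proof depend on it. Let
\[
\cC^\dg=\frac14\sum_\bz\chi(\bz)A(\bz)^\dg,\qquad S=\cP^\dg+\cC^\dg,\qquad
e^S\Omega=\sum_{k\geq0}\Xi_k,
\]
where $\Xi_k$ has $k$ particles of each spin, and let $\Xi_k=0$ for $k<0$.
These vectors are translation invariant. We have $\Xi_1=\cP^\dg\Omega$, and
$\Xi_2$ is the vector $\psi_L$ of \eqref{eq:torus_four} for $\psi=\Phi+\chi$.

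Let $J$ be a homogeneous polynomial of bounded degree in the creation
operators, and let $|J|_1$ be the sum of the absolute values of its
coefficients. After normal ordering, $J^\dg J-\|J\Omega\|^2$ is a combination
of monomials which begin with a creation operator and end with an annihilation
operator. For $k\leq n$ we have
$\|a_x\Xi_k\|^2=\|b_x\Xi_k\|^2\leq\rho\|\Xi_k\|^2$. Therefore
\begin{equation}\label{eq:J}
\|J\Xi_k\|^2=\big(\|J\Omega\|^2+O(\rho|J|_1^2)\big)\|\Xi_k\|^2.
\end{equation}

We first compare the norms of the $\Xi_k$. The identity
$a_0e^S\Omega=[a_0,S]e^S\Omega$ means that
$a_0\Xi_k=b^\dg(\alpha)\Xi_{k-1}+[a_0,\cC^\dg]\Xi_{k-2}$. Hence
\[
\sqrt{k/L^3}\,\|\Xi_k\|\geq\sqrt{Z-C\rho}\,\|\Xi_{k-1}\|-C\|\Xi_{k-2}\|.
\]
For small $\rho$, induction on $k$ shows that $\Xi_k\neq0$ and
\begin{equation}\label{eq:ratio}
\|\Xi_{k-1}\|\leq(1+C\sqrt\rho)\sqrt{\frac k{ZL^3}}\,\|\Xi_k\|,
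\qquad1\leq k\leq n.
\end{equation}

Now let $D=D^j_{0,s}$. We commute its annihilation operators, of which there
are at most three in each term, through $e^S$ in the same way. This gives
\[
D\,\Xi_k=\sum_{i=1}^6J_i\,\Xi_{k-i}.
\]
The $J_i$ are homogeneous polynomials of bounded degree in the creation
operators. They do not depend on $k$, and $|J_i|_1\leq Ce^{-\beta s/4}$. Taking
$k=1$ gives $J_1\Omega=D\cP^\dg\Omega=0$, that is, $J_1=0$. Taking $k=2$ then
gives $J_2\Omega=D\Xi_2$. From \eqref{eq:J} and \eqref{eq:ratio} we obtain
\[
\|D\Xi_n\|\leq\big(\|D\Xi_2\|+C\sqrt\rho\,e^{-\beta s/4}\big)\|\Xi_{n-2}\|.
\]
By the variational principle and \eqref{eq:ratio},
\[
\eps\leq\frac{\pscal{\Xi_n,h_0\Xi_n}}{\|\Xi_n\|^2}
\leq\frac{n(n-1)}{Z^2L^6}\big(\pscal{\Xi_2,h_0\Xi_2}+o(1)\big).
\]
We have seen that $\pscal{\Xi_2,h_0\Xi_2}$ tends to
$\pscal{\Phi+\chi,K(\Phi+\chi)}_\gK$. It remains to optimize over $\chi$.
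\end{proof}

\section{Absence of clusters}\label{sec:clusters}

The operators $D^3_{x,s}$ and $D^4_{x,s}$ only see a third particle in the
symmetric orbitals $g^s_x$. They do not directly control the probability of
finding it at a given site. We now show that, in the ground state, this
probability is nevertheless bounded by the energy. We introduce
\[
\kappa=\|(B_\ue-B_0)\Psi\|,\qquad q(y)=\|a_yB_0\Psi\|=\|b_yB_0\Psi\|,\qquad
\nu=\|B_0\Psi\|^2.
\]
By symmetry, $\kappa$ does not depend on $\ue$ and $q$ is even. The number
$\nu$ is the density of doubly occupied sites.

\begin{proposition}[Absence of clusters]\label{prop:clusters}
Along every dilute sequence we have $\kappa=O(\sqrt\eps)=O(\rho)$. Moreover,
uniformly in $y$,
\begin{equation}\label{eq:clusters}
q(y)+\|a_ya_0\Psi\|\leq C(1+|y|)\rho,\qquad
\|(a_0-b^\dg(\alpha)B_0)\Psi\|\leq C\rho,
\end{equation}
and $Z\nu/\rho\to1$.
\end{proposition}

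\begin{proof}
\textbf{Step 1: Bounds in terms of $\kappa$.}
We have $\|(B_y-B_0)\Psi\|\leq|y|\kappa$. Since $a_yB_y=0$, this gives
\begin{equation}\label{eq:q}
q(y)\leq|y|\kappa.
\end{equation}
By Lemma~\ref{lem:pairs},
\[
a_0-b^\dg(\alpha)B_0=\sum_{z\neq0}\alpha(z)b^\dg(\gamma_z)(B_z-B_0)
+\sum_z\eta(z)R_z.
\]
As $\|\gamma\|_2\leq C\lambda$ by \eqref{eq:decay}, we find for every
$\lambda>0$
\begin{equation}\label{eq:small_lambda}
\|(a_0-b^\dg(\alpha)B_0)\Psi\|\leq C\lambda\kappa+C_\lambda\sqrt\eps.
\end{equation}
Applying $a_y$ and taking $\lambda=1$, we also get
\begin{equation}\label{eq:aa}
\|a_ya_0\Psi\|\leq C(1+|y|)(\kappa+\sqrt\eps).
\end{equation}

\medskip\noindent\textbf{Step 2: A formula for the gradient of $B$.}
Let $\lambda\geq1$. We compute $b_\ue a_0=-a_0b_\ue$ in two ways, using the two
formulas in \eqref{eq:pairs}, and we subtract the results. This gives
\[
\sum_z\big(\eta(z)\gamma(\ue-z)-\eta(\ue-z)\gamma(z)\big)B_z=T_1+T_2,
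\]
where
\begin{align*}
T_1&=\sum_z\Big(\eta(z)\,b^\dg(\gamma_z)b_\ue B_z
-\eta(\ue-z)\,a^\dg(\gamma_z)a_0B_z\Big),\\
T_2&=-\sum_z\Big(\eta(z)\,b_\ue R_z+\eta(\ue-z)\,a_0R'_z\Big).
\end{align*}
The coefficients on the left have sum zero. They differ from
$\alpha(\ue)(\delta_\ue-\delta_0)$ by $O(1/\lambda)$ in the norm $\|\cdot\|_*$,
because $\|\gamma-\delta_0\|_*+\|\eta-\alpha\|_*\leq C/\lambda$. The difference
also has sum zero, so in its contribution we may replace $B_z$ by $B_z-B_0$.
Therefore
\begin{equation}\label{eq:gradient}
\big\|\big(\alpha(\ue)(B_\ue-B_0)-T_1-T_2\big)\Psi\big\|
\leq\frac{C\kappa}\lambda.
\end{equation}
Choosing $\lambda$ large but fixed, we deduce that
\begin{equation}\label{eq:kappa}
\kappa\leq C\sqrt\eps+C\sum_ye^{-\theta|y|}q(y).
\end{equation}

\medskip\noindent\textbf{Step 3: Use of reflection positivity.}
Assume by contradiction that $\kappa>0$ and $\sqrt\eps/\kappa\to0$ along a
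subsequence. We write $X\equiv X'$ when $\|(X-X')\Psi\|=o(\kappa)$. This
relation is preserved by left multiplication with uniformly bounded operators.
Since $\lambda$ is arbitrary in \eqref{eq:small_lambda},
\begin{equation}\label{eq:equiv}
a_y\equiv b^\dg(\alpha_y)B_y.
\end{equation}
Let $f$ be the kernel of $(t+1)^{-1}$, and let
\[
X_a=a(f)a_0,\qquad X_b=b(f)b_0.
\]
Integrating $D^4_{0,s}$ against $e^{-s}$ shows that $a(f)B_0\equiv0$. Hence
$X_a\equiv-b^\dg(\alpha)a(f)B_0\equiv0$, and $X_b\equiv0$ by spin rotation.

Next we use the eigenvalue equation. We have
$[H_L,a_z]=a(\Delta\delta_z)+Ub_z^\dg b_za_z$. Thus $[H_L,X_a]$ is uniformly
bounded. Moreover $[H_L,[H_L,a_ya_0]]$ is a sum of a bounded number of terms
$Ga_{y'}a_{z'}$, with $\|G\|\leq C$ and $|y'-y|+|z'|\leq2$. By \eqref{eq:aa},
this implies $\|[H_L,[H_L,X_a]]\Psi\|\leq C\kappa$. With $E=E_L(n)$ we get
\[
\|[H_L,X_a]\Psi\|^2=\|(H_L-E)X_a\Psi\|^2
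\leq\|X_a\Psi\|\,\|(H_L-E)^2X_a\Psi\|=o(\kappa^2).
\]
It follows that $[[H_L,X_a],X_b]\equiv0$. Only the interaction contributes to
this double commutator, and
\[
[[H_L,X_a],X_b]=-U\sum_y[a_y^\dg a_y,X_a]\,[b_y^\dg b_y,X_b]
=U\sum_{y\neq0}f(y)^2B_yB_0-UX_aX_b.
\]
Hence $\sum_yf(y)^2B_yB_0\equiv0$. By \eqref{eq:RP} there is no cancellation in
this sum. Since $f(y)$ has a positive limit, we conclude that
\begin{equation}\label{eq:BB}
B_yB_0\equiv0\qquad\text{for every fixed }y.
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
Fix $y\neq0$. From \eqref{eq:equiv}, \eqref{eq:B} and \eqref{eq:BB} we obtain
\[
a_yB_0=B_0a_y\equiv B_0b^\dg(\alpha_y)B_y\equiv-\alpha(y)a_0B_y.
\]
In the same way $a_0B_y\equiv-\alpha(y)a_yB_0$. Therefore
$(1-\alpha(y)^2)a_yB_0\equiv0$, and $q(y)=o(\kappa)$ by \eqref{eq:alpha}. By
\eqref{eq:q} and dominated convergence, the right side of \eqref{eq:kappa} is
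$o(\kappa)$. This is a contradiction.

We have proved that $\kappa=O(\sqrt\eps)$, which is $O(\rho)$ by
Proposition~\ref{prop:upper}. The estimates \eqref{eq:clusters} now follow from
Step~1. Finally, $\|a_0\Psi\|^2=\rho$ and
\[
\|b^\dg(\alpha)B_0\Psi\|^2=Z\nu-\|b(\alpha)B_0\Psi\|^2=Z\nu+O(\rho^2).
\]
The second estimate in \eqref{eq:clusters} then gives
$Z\nu=\rho+O(\rho^{3/2})$.
\end{proof}

\section{Geometric localization and convergence}\label{sec:geom}

\subsection{Definition and properties}

\subsubsection{Localization}

For $Q\subset\T_L$, let $P_Q^k$ be the projection onto the states with exactly
$k$ particles in $Q$. Then
\begin{equation}\label{eq:sectors}
P_Q^k=\sum_{Y\subset Q,\ |Y|=k}A_Y^\dg P_Q^0A_Y.
\end{equation}
The vectors $P_Q^0A_Y\Psi$ with $Y\subset Q$ have a simple meaning. Their Gram
matrix is the $k$-particle component of the \emph{geometric localization} of
$\Psi$ in $Q$, in the sense of \cite{DG} and \cite[Section~3]{Lewin}.

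We take for $Q$ a cube of side $r=\lfloor\rho^{-1/6}\rfloor$. This is much
larger than a dimer and much smaller than the distance between dimers. To
preserve translation invariance, we average over the $r^3$ positions of $Q$
which contain the origin. Denoting the average by $\bE$, we let
\[
\Pi=\bE\,P_Q^0,\qquad
\cW=2\sum_{j=1}^4\int_0^\infty\bE\,\|P_Q^{k_j}D^j_{0,s}\Psi\|^2\,ds\ \leq\ \eps.
\]
Thus $\cW$ is the part of the energy which comes from isolated collisions of
four particles. We have $P^0_Qb^\dg_x=0$ for $x\in Q$, and a fixed site lies in
$Q$ with probability $1-o(1)$. Hence
\begin{equation}\label{eq:creation}
\|\Pi^{1/2}b^\dg(f)\|^2\leq\bE\sum_{x\notin Q}f(x)^2\longrightarrow0
\qquad\text{if }\|f\|_*\leq C,
\end{equation}
and the same holds for $a^\dg(f)$.

We also need a larger cube $\Lambda$, of side $\ell$, which contains several
dimers. By passing to subsequences, it is enough to consider two cases.
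\begin{enumerate}
\item[(a)] If $n\to\infty$, we fix any integer $M\geq2$ and choose $\ell$ with
$\nu\ell^3\to M$. Then $\ell/L\to0$.
\item[(b)] If $n$ is constant, we take $M=n$ and $\ell=L$. The cube $\Lambda$
is then the torus cut along three planes.
\end{enumerate}
In both cases $\ell^3$ is of order $1/\rho$. From now on, $\bE$ also includes
an independent average over the $\ell^3$ positions of $\Lambda$ which contain
the origin.

To reduce the weight of overcrowded cubes, let
$\cN_\Lambda=\sum_{x\in\Lambda}B_x^\dg B_x$ and
\[
\omega_\Lambda=\min\Big(1,\frac{2M}{\cN_\Lambda+1}\Big),\qquad
\Theta=\bE\,P_Q^0\,\omega_\Lambda.
\]
The weight is chosen so that
\begin{equation}\label{eq:weight}
\sum_{x\in\Lambda}B_x^\dg\,\omega_\Lambda B_x=\min(\cN_\Lambda,2M).
\end{equation}
The operators $P_Q^0$ and $\omega_\Lambda$ are functions of the occupation
numbers, and $0\leq\Theta\leq\Pi\leq1$. A translation by $x$ changes $\Pi$ and
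$\Theta$ by at most $C|x|/r$ in operator norm.

\subsubsection{Convergence results}

The next two lemmas play the roles of the geometric compactness and of the
lower semi-continuity in \cite[Section~2]{Lewin}.

\begin{lemma}[Compactness]\label{lem:compact}
There are a subsequence, a Hilbert space $\gX$ and an $\gX$-valued four-body
function $\psi$ such that, for all $\bz,\bz'$,
\begin{equation}\label{eq:limit}
\boxed{\nu^{-2}\pscal{A(\bz)\Psi,\Theta A(\bz')\Psi}
\longrightarrow\pscal{\psi(\bz),\psi(\bz')}_\gX.}
\end{equation}
Moreover $\psi(\bz+x)=V_x\psi(\bz)$ for a unitary representation $V$ of $\Z^3$
on $\gX$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:clusters},
\begin{equation}\label{eq:A_bound}
\nu^{-1}\|A(\bz)\Psi\|\leq\nu^{-1}\|a_{x_2}a_{x_1}\Psi\|\leq C(1+|x_1-x_2|).
\end{equation}
The kernels in \eqref{eq:limit} therefore converge pointwise along a
subsequence. The limit is positive semi-definite, so it is the Gram kernel of
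vectors $\psi(\bz)$ which span a Hilbert space $\gX$. These vectors inherit the
antisymmetry of $A(\bz)$ and the bound \eqref{eq:A_bound}. The limiting kernel
is translation invariant, because $\Psi$ is invariant and $\Theta$ is
asymptotically invariant in norm. This defines $V$.
\end{proof}

\begin{lemma}[Lower semi-continuity]\label{lem:lsc}
Along this subsequence, $\cE(\psi)\leq\liminf\cW/\nu^2$.
\end{lemma}

\begin{proof}
Fix $j$ and $s$, and let $Y$ be a configuration of $k_j$ particles with the
appropriate spins. We put $A_YD^j_{0,s}$ in normal order. The result is a
combination of the operators $A(\bz)$, plus the term
$\frac U2b^\dg(g^s)A_YB_0$ if $j=1$, or the term $-\frac U2a^\dg(g^s)A_YB_0$ if
$j=2$. The coefficients of the $A(\bz)$ decay exponentially, and they converge
to those which define $(D^j_{0,s}\psi)(Y)$.

We have $\|A_YB_0\Psi\|=O(\nu)$ by \eqref{eq:clusters}. By
\eqref{eq:creation}, the additional term is thus $o(\nu)$ after multiplication
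by $\Theta^{1/2}$. Using \eqref{eq:limit} and \eqref{eq:A_bound}, we obtain
\[
\|A_YD^j_{0,s}\Psi\|=O(\nu),\qquad
\nu^{-1}\|\Theta^{1/2}A_YD^j_{0,s}\Psi\|\longrightarrow
\|(D^j_{0,s}\psi)(Y)\|_\gX.
\]
A finite family of such configurations is contained in $Q$ with probability
$1-o(1)$. Hence \eqref{eq:sectors} and $\Theta\leq\Pi$ give
\[
\liminf\nu^{-2}\,\bE\|P_Q^{k_j}D^j_{0,s}\Psi\|^2
\geq\sum_Y\|(D^j_{0,s}\psi)(Y)\|_\gX^2,
\]
first for finite sums and then for the full sum. We conclude by Fatou's lemma
in $s$.
\end{proof}

It remains to show that the limit is not too small. We use the
Poincar\'e--Sobolev inequalities on a discrete cube,
\begin{equation}\label{eq:Sobolev}
\|F-\overline F\|_6\leq C\|\nabla F\|_2,\qquad
\|F-\overline F\|_2\leq C\|\nabla F\|_{6/5}.
\end{equation}
Here $F$ takes its values in a Hilbert space, $\overline F$ is its average, and
$\nabla F$ is the family of its differences along the edges of the cube. The
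norms refer to the counting measure, and $C$ does not depend on the side of the
cube. Both follow by multilinear interpolation from the classical inequalities
on a cube of $\mathbb R^3$.

\begin{lemma}[Behavior at infinity]\label{lem:infinity}
The function $u(y)=\psi(y,0;y,0)$ satisfies $\nabla u\in\ell^2$. It has a limit
$u_\infty\in\gX$ at infinity, and
\[
\|u_\infty\|^2\geq1-\frac1M,\qquad V_xu_\infty=u_\infty\quad\text{for all }x.
\]
Furthermore $\liminf\kappa/\nu>0$ along the subsequence.
\end{lemma}

The proof transports a count of the pairs of dimers in $\Lambda$ down to finite
distances. The count uses convexity, as in \cite{LY}.

\begin{proof}
For given $Q$ and $\Lambda$, let
\[
F(y)=\nu^{-1}P_Q^0\,\omega_\Lambda^{1/2}B_yB_0\Psi.
\]
Then $\bE\pscal{F(y),F(y')}\to\pscal{u(y),u(y')}$. The average $\overline F$
and the gradient $\nabla F$ are taken on $\Lambda$. By translation invariance,
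averaging over the position of $\Lambda$ amounts to fixing $\Lambda$, replacing
$B_0$ by $B_x$ and averaging over $x\in\Lambda$.

\medskip\noindent\textbf{Step 1: The gradient.}
Dropping $P_Q^0$ and using \eqref{eq:weight}, we find
\begin{equation}\label{eq:gradF}
\bE\|\nabla F\|_2^2\leq\frac1{\nu^2\ell^3}\sum_{\{y,y'\}}\sum_{x\in\Lambda}
\|\omega_\Lambda^{1/2}B_x(B_y-B_{y'})\Psi\|^2\leq\frac{6M\kappa^2}{\nu^2},
\end{equation}
where $\{y,y'\}$ runs over the edges of $\Lambda$. The right side is bounded by
Proposition~\ref{prop:clusters}. A fixed edge belongs to $\Lambda$ with
probability $1-o(1)$, and $\|F(y)-F(y')\|\leq\kappa/\nu$ on every edge. Hence
$\nabla u\in\ell^2(\Z^3)$.

By \eqref{eq:Sobolev}, the averages of $u$ over two cubes $S\subset S'$ differ
by at most $C|S|^{-1/6}\|\nabla u\|_2$. Along increasing cubes they therefore
converge to a vector $u_\infty$, and $u-u_\infty\in\ell^6$ by Fatou's lemma. In
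particular $u(y)\to u_\infty$. The function $\psi(x,y;x,y)$ is symmetric in $x$
and $y$, so
\[
V_\ue u(y-\ue)-u(y)=V_y\big(u(\ue-y)-u(-y)\big).
\]
Letting $|y|\to\infty$ gives $V_\ue u_\infty=u_\infty$.

\medskip\noindent\textbf{Step 2: Counting pairs of dimers.}
We claim that
\begin{equation}\label{eq:count}
\bE\,\ell^{-3}\sum_{y\in\Lambda}\|F(y)\|^2\geq1-\frac1M-o(1).
\end{equation}
We first remove $P_Q^0$. If $Q$ is not empty after applying $B_y$, it was not
empty before. By \eqref{eq:weight} and \eqref{eq:clusters}, the error is thus
at most
\[
\frac{2M}{\nu^2\ell^3}\,\bE\|(1-P_Q^0)B_0\Psi\|^2
\leq\frac{4M}{\nu^2\ell^3}\sum_{|y|\leq3r}q(y)^2=O(\rho r^5)=o(1).
\]

In case (a), what remains on the left of \eqref{eq:count} is
$(\nu\ell^3)^{-2}\pscal{\Psi,\cN_\Lambda\min(\cN_\Lambda-1,2M)\Psi}$. For every
integer $k\geq0$,
\[
k\min(k-1,2M)\geq(2M-1)k-M^2.
\]
Since $\pscal{\Psi,\cN_\Lambda\Psi}=\nu\ell^3\to M$, we get \eqref{eq:count}.

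In case (b), the weight equals $1$ on the vectors $B_yB_0\Psi$, and what
remains is $\nu^{-2}L^{-3}\sum_y\|B_yB_0\Psi\|^2$. With
$\Xi=(a_0-b^\dg(\alpha)B_0)\Psi$, formula \eqref{eq:B} gives
\[
B_ya_0\Psi=b^\dg(\alpha)B_yB_0\Psi-\alpha(y)a_yB_0\Psi+B_y\Xi.
\]
We take $\ell^2$ norms in $y$. The left side has the norm $\sqrt{(n-1)\nu}$.
The last two terms are $O(\rho)$, by \eqref{eq:clusters} and because
$\sum_y\|B_y\Xi\|^2\leq n\|\Xi\|^2$. Hence
$Z\sum_y\|B_yB_0\Psi\|^2\geq(n-1-o(1))\nu$. This implies \eqref{eq:count},
since $Z\nu L^3\to n=M$.

\medskip\noindent\textbf{Step 3: Conclusion.}
For $S\subset\Lambda$, H\"older's inequality and \eqref{eq:Sobolev} give
\begin{equation}\label{eq:S}
\frac1{|S|}\sum_{y\in S}\|F(y)-\overline F\|^2\leq C|S|^{-1/3}\|\nabla F\|_2^2.
\end{equation}
With $S=\Lambda$, we deduce from \eqref{eq:gradF} and \eqref{eq:count} that
$\bE\|\overline F\|^2\geq1-1/M-o(1)$. We also have
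$\|\overline F\|^2\leq2M/(\nu\ell^3)=O(1)$ by \eqref{eq:weight}. For a fixed
finite set $S\subset\Z^3$, the positions of $\Lambda$ which do not contain $S$
can therefore be discarded. Using \eqref{eq:S} again and passing to the limit,
we obtain
\[
\Big(\frac1{|S|}\sum_{y\in S}\|u(y)\|^2\Big)^{1/2}
\geq\sqrt{1-\frac1M}-\frac{C\sqrt M}{|S|^{1/6}}\,\liminf\frac\kappa\nu.
\]
Letting $S$ increase to $\Z^3$ gives the bound on $u_\infty$. Taking $S=\{0\}$
gives the last assertion, since $u(0)=0$.
\end{proof}

\subsection{Application: the ground state energy}

\begin{theorem}[Energy of the dilute gas of dimers]\label{thm:energy}
Let $U>U_c$, and let $\ga$ be the scattering length of
Definition~\ref{def:a}. Then $0<\ga<\ga_{\rm BCS}$, and
\begin{equation}\label{eq:main}
\boxed{E_L(n)=-\beta n+\frac{2\pi\ga}m\,\frac{n(n-1)}{L^3}\,\big(1+o(1)\big)}
\end{equation}
as $n/L^3\to0$, uniformly in $n\geq2$ and $L$.
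\end{theorem}

Because of the uniformity, we may first take the thermodynamic limit at a fixed
density $\rho$ and then let $\rho\to0$. This gives \eqref{eq:intro_formula}.

\begin{remark}
The case $n=2$ identifies $\ga$ with the finite-volume energy shift of four
particles:
\[
\frac{4\pi\ga}m=\lim_{L\to\infty}L^3\big(E_L(2)+2\beta\big).
\]
Formula \eqref{eq:main} then says that each of the $n(n-1)/2$ pairs of dimers
contributes this same shift, to leading order.\dqed
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
It suffices to consider dilute sequences as in cases (a) and (b). Given $M$, we
pass to a subsequence along which $\cW/\nu^2$ tends to its lower limit, and we
apply Lemmas~\ref{lem:compact}--\ref{lem:infinity}. The scalar four-body
function
\[
\widetilde\psi(\bz)=\frac{\pscal{u_\infty,\psi(\bz)}_\gX}{\|u_\infty\|^2}
\]
is invariant, since $V_xu_\infty=u_\infty$. It satisfies the assumptions of
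Lemma~\ref{lem:relaxed}. Therefore
\[
\liminf\frac\cW{\nu^2}\geq\cE(\psi)\geq\|u_\infty\|^2\,\cE(\widetilde\psi)
\geq\Big(1-\frac1M\Big)\sigma.
\]
In case (b) we have $M=n$. In case (a) we let $M\to\infty$, which is allowed
because $\cW$ does not depend on $M$. Recall that $Z\nu/\rho\to1$. Together
with Proposition~\ref{prop:upper}, we obtain in both cases
\begin{equation}\label{eq:sandwich}
\frac{n(n-1)}{Z^2L^6}\big(\sigma-o(1)\big)\leq\cW\leq\eps
\leq\frac{n(n-1)}{Z^2L^6}\big(\sigma+o(1)\big).
\end{equation}
By Proposition~\ref{prop:clusters} and the last assertion of
Lemma~\ref{lem:infinity}, we have $\eps\geq c\kappa^2\geq c'\rho^2$ along a
subsequence. Hence $\sigma>0$. Formula \eqref{eq:main} follows from
\eqref{eq:eps} and \eqref{eq:sandwich}, since $\beta_L-\beta=o(L^{-3})$. The
inequality $\ga<\ga_{\rm BCS}$ was shown in Example~\ref{ex:BCS}.
\end{proof}

\subsection{Application: condensation of the pairs}

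According to Yang \cite{Yang}, fermion pairs are condensed when the two-body
density matrix has an eigenvalue of order $n$. Its component for opposite spins
is the operator $\Gamma$ on $\ell^2(\T_L\times\T_L)$ with kernel
\[
\Gamma(x,y;x',y')=\pscal{b_{y'}a_{x'}\Psi,b_ya_x\Psi}.
\]
The normalized wavefunction of a dimer at rest is
$\varphi_L(x,y)=(ZL^3)^{-1/2}\alpha(x-y)$.

\begin{theorem}[Bose--Einstein condensation of dimers]\label{thm:BEC}
Let $U>U_c$. If $L\to\infty$ with $n\geq2$ and $n/L$ bounded, then
\begin{equation}\label{eq:BEC}
\boxed{\frac1n\pscal{\varphi_L,\Gamma\varphi_L}\longrightarrow1.}
\end{equation}
\end{theorem}

When $n/L$ has a positive limit, the interaction energy per dimer is comparable
to the kinetic gap of the box. This is the Gross--Pitaevskii regime, and the
limit may be arbitrarily large. The proof uses that, by \eqref{eq:sandwich},
collisions account for the whole energy to leading order. Isolated dimers must
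then be at rest. Its second step is the argument of Lieb and Seiringer
\cite{LS}.

\begin{proof}
We may again assume that $n$ is constant or tends to infinity.

\medskip\noindent\textbf{Step 1: Isolated dimers are at rest.}
We claim that
\begin{equation}\label{eq:rest}
\|\Pi^{1/2}(B_\ue-B_0)\Psi\|=o(\rho).
\end{equation}
Fix $\lambda\geq1$ and consider the operators $T_1$ and $T_2$ in
\eqref{eq:gradient}. We have $\|\Pi^{1/2}T_1\Psi\|=o(\rho)$ by
\eqref{eq:creation}, \eqref{eq:clusters} and dominated convergence.

The projections $P_Q^1$ and $P_Q^3$ are orthogonal, so \eqref{eq:sandwich}
gives
\[
\bE\|P_Q^1R_0\Psi\|^2\leq C\lambda\int_0^\infty\bE\|P_Q^1D^1_{0,s}\Psi\|^2\,ds
\leq C\lambda(\eps-\cW)=o(\rho^2).
\]
For $y\in Q$ we have $b_y^\dg P_Q^0b_y\leq P_Q^1$. As $\|R_0\Psi\|=O(\rho)$, it
follows that $\|\Pi^{1/2}b_yR_0\Psi\|=o(\rho)$ for every fixed $y$. Since $\Pi$
is asymptotically translation invariant, we get
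$\|\Pi^{1/2}b_\ue R_z\Psi\|=o(\rho)$ for every fixed $z$. The same holds for
$a_0R'_z$, and hence $\|\Pi^{1/2}T_2\Psi\|=o(\rho)$.

By \eqref{eq:gradient}, the left side of \eqref{eq:rest} is at most
$C\rho/\lambda+o(\rho)$. The claim follows because $\lambda$ is arbitrary.

\medskip\noindent\textbf{Step 2: The Poincar\'e inequality.}
For a configuration $Y$ of $2n-2$ particles, let
$f_Y(x)=\pscal{\Omega,A_YB_x\Psi}$. Let $\Pi_x(Y)$ be the value on $Y$ of the
translate of $\Pi$ by $x$. It equals $1$ except for at most $16nr^3$ sites $x$.
We apply the second inequality in \eqref{eq:Sobolev}, and then H\"older's
inequality separately on these sites and on the others. This gives
\[
\sum_x|f_Y(x)-\overline{f_Y}|^2\leq
C\sum_{x,\ue}\Big(L^2\,\Pi_x(Y)+(nr^3)^{2/3}\Big)|f_Y(x+\ue)-f_Y(x)|^2,
\]
where $\overline{f_Y}$ is the average of $f_Y$. We sum over $Y$ and divide by
$L^3$. With $\overline B=L^{-3}\sum_xB_x$, we find
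\[
0\leq\nu-\|\overline B\Psi\|^2\leq
CL^2\Big(\sum_\ue\|\Pi^{1/2}(B_\ue-B_0)\Psi\|^2+(\rho r^3)^{2/3}\kappa^2\Big)
=o(L^2\rho^2).
\]
Since $L^2\rho=n/L$ is bounded, we conclude that
$Z\|\overline B\Psi\|^2/\rho\to1$.

Finally, \eqref{eq:clusters} and the anticommutation relations give
$\|(b(\alpha_x)a_x-ZB_x)\Psi\|\leq C\rho$. Therefore
\[
\pscal{\varphi_L,\Gamma\varphi_L}
=\frac1{ZL^3}\Big\|\sum_xb(\alpha_x)a_x\Psi\Big\|^2
=ZL^3\big(\|\overline B\Psi\|+O(\rho)\big)^2=n\big(1+o(1)\big),
\]
which is \eqref{eq:BEC}.
\end{proof}

\begin{remark}
In the thermodynamic limit, Proposition~\ref{prop:clusters} still gives
\[
{\rm Re}\,\pscal{B_x\Psi,B_0\Psi}\geq\nu\big(1-C\rho|x|^2\big).
\]
The dimers are thus coherent at all distances much smaller than $\rho^{-1/2}$,
far beyond their mean spacing. We do not prove long-range order in that
limit.\dqed
\end{remark}

\end{document}
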